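\documentclass[11pt]{amsart}

\usepackage{amsmath, amsthm, amsfonts, amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\co}{\colon\thinspace}
\DeclareMathOperator{\const}{const}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\UW}{UW}
\DeclareMathOperator{\HC}{HC}
\DeclareMathOperator{\Waist}{Waist}

\begin{document}

\title{Macroscopic stability and the waist--width inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use a macroscopic stability inequality in families to prove that if a compact metric space maps to an $m$--dimensional space with fibers of small $k$--dimensional volume, then its Urysohn $(m+k-1)$--width is small.  This gives Gromov's conjectured waist--width inequality, in all dimensions, for the waist defined by fibers of maps.  For the waist defined by slicing the $\mathbb{Z}_2$--fundamental class of a closed $n$--manifold into $k$--dimensional slices, we show that the conjectured inequality is true when $k \geq n-1$ and false, already on the sphere, whenever $1 \leq k \leq n-2$.
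\end{abstract}

\maketitle

\section{Introduction}

Our first result bounds the width of a space in terms of the sizes of the fibers of any map defined on it.

\begin{theorem}\label{fiber-thm}
Let $X$ be a compact metric space, and let $f \co X \rightarrow Y$ be a continuous map to a metric space of covering dimension at most $m$.  Let $k \geq 1$ be an integer and let $R > 0$.  Suppose that for all $p \in X$ and $y \in Y$ we have
\[\HC_k\big(f^{-1}(y) \cap \overline{B}(p, R)\big) < \left(\frac{R}{8k(m+1)}\right)^k.\]
Then $\UW_{m+k-1}(X) \leq 2R$.  In particular, every such map $f$, with no hypothesis on its fibers, satisfies
\[\UW_{m+k-1}(X) \leq 16k(m+1) \cdot \sup_{y \in Y} \HC_k\big(f^{-1}(y)\big)^{1/k}.\]
\end{theorem}

Here the \textbf{\textit{Urysohn width}} $\UW_d(X)$ is the infimal $w$ such that $X$ has a finite cover by open sets of diameter at most $w$, with no point in more than $d+1$ of the sets.  The \textbf{\textit{Hausdorff content}} $\HC_k(A)$ is the infimum of $\sum r_i^k$ over finite covers of $A$ by open balls of radii $r_i$.  For compact $A$ it is at most $\const(k)$ times the $k$--dimensional Hausdorff measure, so the theorem applies to fibers of small volume.  The projection $[0,1]^{m+k-1} \rightarrow [0,1]^m$ shows that the index $m+k-1$ cannot be lowered.

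The motivation is the waist--width conjecture from Gromov's problem list~\cite{Gromov17}.  For a closed connected Riemannian $n$--manifold $M$ and $1 \leq k \leq n$, it predicts the inequality
\begin{equation}\label{conj}
\UW_{n-1}(M) \leq \const(n) \cdot \Waist_k(M)^{1/k},
\end{equation}
where the waist measures how efficiently $M$ can be swept out by $k$--dimensional slices.  Two notions of waist are in common use (see~\cite{Gromov83, Gromov03, Guth09}), and we decide~(\ref{conj}) for both.  In the first, the slices are the fibers of a continuous map $M \rightarrow \mathbb{R}^{n-k}$.  For this notion, Theorem~\ref{fiber-thm} with $m = n-k$ proves~(\ref{conj}) for all $n$ and $k$.

The second notion is homological, and we reserve the symbol $\Waist_k$ for it.  By a $d$--dimensional pseudomanifold we mean a finite simplicial complex that is a union of $d$--simplices, with each $(d-1)$--simplex contained in exactly two of them.  A \textbf{\textit{$k$--sliced cycle}} is an $n$--dimensional pseudomanifold $P$ together with a piecewise linear map to an $(n-k)$--dimensional pseudomanifold $Q$, such that all fibers, called slices, have dimension at most $k$.  The \textbf{\textit{$\mathbb{Z}_2$--waist}} $\Waist_k(M)$ is the infimal $w$ such that some $k$--sliced cycle has a Lipschitz map $\varphi \co P \rightarrow M$ of degree $1$ mod $2$ under which every slice has $k$--volume at most $w$, counted with multiplicity.  For this notion the answer depends on the codimension.

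\begin{theorem}\label{waist-thm}
Let $1 \leq k \leq n$.  If $k \geq n-1$, then every closed connected Riemannian $n$--manifold satisfies~(\ref{conj}).  If $k \leq n-2$, then there are Riemannian metrics on $S^n$ with $\UW_{n-1} \geq \frac{\pi}{2}$ and with $\Waist_k$ arbitrarily small.
\end{theorem}

The case $k = n$ of~(\ref{conj}) bounds width by volume and is a theorem of Guth~\cite{Guth17}.  Its extension to Hausdorff content, which is the case $m = 0$ of Theorem~\ref{fiber-thm}, is due to Liokumovich, Lishak, Nabutovsky, and Rotman~\cite{LLNR22}, with a shorter proof by Papasoglu~\cite{Papasoglu20} and improved constants by Nabutovsky~\cite{Nabutovsky22}.  For $k < n$, Gromov's isoperimetric argument~\cite{Gromov83} bounds the filling radius in terms of the waist; see also~\cite{NRS21}.  The filling radius is a smaller invariant than the width, so that argument does not give~(\ref{conj}).  Nor can Theorem~\ref{fiber-thm} be deduced by applying the case $m = 0$ to each fiber: Balitskiy and Berdnikov~\cite{BB22} give maps for which every fiber has tiny $\UW_{k-1}$ while $\UW_{m+k-1}(X)$ is large.

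The hypothesis of Theorem~\ref{fiber-thm} involves only balls of radius $R$, so it can be read as a positive lower bound on macroscopic scalar curvature along the fibers.  For example, a closed essential $n$--manifold $M$ has systole at most $3\UW_{n-1}(M)$~\cite{Gromov83}.  Thus, for every continuous map from $M$ to an $(n-k)$--dimensional space and every $R$ less than one sixth of the systole, some fiber has $k$--volume at least $\const(n) \cdot R^k$ inside a single ball of radius $R$.

Our method comes from the macroscopic stability inequality of Guth~\cite{Guth10}, of which Alpert~\cite{Alpert17} gave a $\mathbb{Z}$--coefficient version.  That inequality bounds the local area of an almost-minimizing hypersurface by comparison with a sphere.  Alpert observed that when there are several sheets that do not cancel, one can bound each sheet separately, and that the least-area replacements of the sheets do not cross.  Our proofs have loosely similar features: we use one almost-minimizing sheet for each small piece of $Y$ to prove Theorem~\ref{fiber-thm}, and we use an uncrossing argument to treat the $\mathbb{Z}_2$--waist in codimension $1$.  In higher codimension, the cancellation of sheets mod $2$ is what produces the counterexamples.

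Section~\ref{section-fibers} contains the stability inequality, its version for families, and the proof of Theorem~\ref{fiber-thm}.  The positive half of Theorem~\ref{waist-thm} is proved in Section~\ref{section-one}, and the negative half in Section~\ref{section-higher}.

\section{Stability lemma and fibers of maps}\label{section-fibers}

Throughout this section $X$ and $f \co X \rightarrow Y$ are as in Theorem~\ref{fiber-thm}.  Replacing $Y$ by $f(X)$, we assume that $Y$ is compact.  We fix $\delta > 0$, and for each integer $j \geq 0$ we define $\HC_j^\delta$ in the same way as $\HC_j$, but using only balls of radius at most $\delta$.  This quantity is finite, monotone, and subadditive, and it is additive on pairs of sets at distance greater than $2\delta$.  If $\HC^\delta_j(A) < v$, then the same bound holds for some open neighborhood of $A$.  If $\HC_0^\delta(A) < 1$, then $A$ is empty.

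We call a closed set $F \subset X$ \textbf{\textit{$(j, R, v)$--thin}} if $\HC_j^\delta(F \cap \overline{B}(p, R)) < v$ for every $p \in X$.  A closed subset $Z \subset F$ is \textbf{\textit{$R$--separating}} in $F$ if every connected subset of $F \setminus Z$ has diameter at most $2R$.  These subsets play the role of hypersurfaces.  The idea of minimizing among them, rather than in a homology class, is Papasoglu's, and the next lemma is a version of a lemma from~\cite{Papasoglu20, Nabutovsky22}.

\begin{lemma}[Macroscopic stability inequality for one sheet]\label{one-sheet}
Let $j \geq 1$ and $R \geq 4\delta$.  Every $(j, R, v)$--thin set $F$ has an $R$--separating subset that is $(j-1, R-4\delta, 2v/\delta)$--thin.
\end{lemma}

\begin{proof}
The set $F$ is $R$--separating in itself, so we may choose an $R$--separating subset $Z$ for which $\HC^\delta_{j-1}(Z)$ is within $v/\delta$ of the infimum.  Let $p \in X$, and cover $F \cap \overline{B}(p, R)$ by balls of radii $r_i \leq \delta$ with $\sum r_i^j < v$.  The values of $t$ for which the $i$th ball meets the sphere $S(p, t)$ lie in an interval of length $2r_i$.  Averaging over $t \in (R-2\delta, R)$, we find such a $t$ with
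\[\HC^\delta_{j-1}(F \cap S(p, t)) \leq \frac{1}{2\delta}\sum_i 2r_i \cdot r_i^{j-1} < \frac{v}{\delta}.\]

Let $Z' = (Z \setminus B(p, t)) \cup (F \cap S(p, t))$.  A connected subset of $F \setminus Z'$ misses the sphere, so it either lies in $B(p, t)$ or lies outside that ball and misses $Z$.  Hence $Z'$ is $R$--separating.  The sets $Z \cap \overline{B}(p, R-4\delta)$ and $Z \setminus B(p, t)$ are at distance greater than $2\delta$, so
\begin{align*}
\HC^\delta_{j-1}\big(Z \cap \overline{B}(p, R-4\delta)\big) + \HC^\delta_{j-1}\big(Z \setminus B(p, t)\big) &\leq \HC^\delta_{j-1}(Z)\\
&\leq \HC^\delta_{j-1}(Z') + v/\delta\\
&< \HC^\delta_{j-1}\big(Z \setminus B(p, t)\big) + 2v/\delta.
\end{align*}
Canceling the common term finishes the proof.
\end{proof}

There is no reason for the minimizing sheets in different fibers to vary continuously.  We therefore let each sheet serve for all the fibers over a small piece of $Y$, and where pieces meet we keep all of their sheets.  For $A \subset X$ we write $A_y = A \cap f^{-1}(y)$.

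\begin{lemma}[Macroscopic stability inequality in families]\label{many-sheets}
Let $j \geq 1$ and $R \geq 4\delta$, and let $A \subset X$ be a closed set such that every $A_y$ is $(j, R, v)$--thin.  Then there is a closed set $Z \subset A$ such that every $Z_y$ is $R$--separating in $A_y$ and is $(j-1, R-4\delta, 2(m+1)v/\delta)$--thin.
\end{lemma}

\begin{proof}
We claim that each $y \in Y$ has a closed neighborhood $V$ such that $A \cap f^{-1}(V)$ is $(j, R, v)$--thin.  Otherwise there are points $p_i \in X$ such that each of the sets
\[A \cap f^{-1}\big(\overline{B}(y, 1/i)\big) \cap \overline{B}(p_i, R)\]
has $\HC_j^\delta \geq v$.  Pass to a subsequence with $p_i \rightarrow p$, and choose an open set $U$ containing $A_y \cap \overline{B}(p, R)$ with $\HC^\delta_j(U) < v$.  By compactness $U$ contains the displayed set for large $i$, which is a contradiction.

Because $\dim Y \leq m$, we can cover $Y$ by finitely many closed sets $V_1, \ldots, V_s$, each contained in a neighborhood from the claim, with no point in more than $m+1$ of them.  Let $Z^i$ be the subset of $A \cap f^{-1}(V_i)$ given by Lemma~\ref{one-sheet}, and let $Z = Z^1 \cup \cdots \cup Z^s$.  If $y \in V_i$, then a connected subset of $A_y \setminus Z$ lies in $(A \cap f^{-1}(V_i)) \setminus Z^i$, so it has diameter at most $2R$.  The fiber over $y$ meets only those sheets $Z^i$ with $y \in V_i$.  There are at most $m+1$ of these, so subadditivity gives the thinness of $Z_y$.
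\end{proof}

After $k$ applications of the lemma nothing is left, and the distances to the intermediate sets supply the $k-1$ extra coordinates that we need.

\begin{proof}[Proof of Theorem~\ref{fiber-thm}]
Put $\delta = \frac{R}{4k}$ and $v_j = \big(\frac{\delta}{2(m+1)}\big)^j$.  A cover with $\sum r_i^k < v_k$ uses only radii less than $\delta$, so the hypothesis says that every fiber of $f$ is $(k, 4k\delta, v_k)$--thin.  By Lemma~\ref{many-sheets} there are closed sets
\[X = A^k \supset A^{k-1} \supset \cdots \supset A^0\]
such that every $A^j_y$ is $(j, 4j\delta, v_j)$--thin, and every connected subset of $A^j_y \setminus A^{j-1}_y$ has diameter at most $8j\delta \leq 2R$.  Because $v_0 = 1$, the set $A^0$ is empty.

Let $d_j \co X \rightarrow \mathbb{R}$ be the distance to $A^j$, or the constant $1$ if $A^j$ is empty, and consider
\[G = (f, d_1, \ldots, d_{k-1}) \co X \rightarrow Y \times \mathbb{R}^{k-1}.\]
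The value $G(x)$ determines $f(x)$ and determines which of the sets $A^j$ contain $x$.  Thus each fiber of $G$ lies in a single set $A^j_y \setminus A^{j-1}_y$, and its components have diameter at most $2R$.

Let $\varepsilon > 0$ and $z \in G(X)$.  In a compact metric space each component has arbitrarily small neighborhoods that are both open and closed.  Therefore $G^{-1}(z)$ is covered by finitely many disjoint open subsets of $X$ of diameter less than $2R + \varepsilon$.  By compactness these sets also cover the preimage of a neighborhood of $z$.  The compact set $G(X)$ has dimension at most $m+k-1$, so these neighborhoods admit a finite open refinement with no point in more than $m+k$ sets.  The preimage of each set of the refinement is a finite disjoint union of open sets of diameter less than $2R+\varepsilon$.  All of these open sets together cover $X$, with no point in more than $m+k$ of them.  Letting $\varepsilon \rightarrow 0$ gives $\UW_{m+k-1}(X) \leq 2R$.

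The last assertion of the theorem follows by taking any $R$ greater than $8k(m+1)\sup_y \HC_k(f^{-1}(y))^{1/k}$.
\end{proof}

\section{Codimension one}\label{section-one}

The slices of a sliced cycle may cross each other in $M$, so Theorem~\ref{fiber-thm} does not apply to them directly.  In codimension $1$ we can remove the crossings by minimizing, as happens with the dividers in~\cite{Alpert17}.  Chambers and Liokumovich~\cite{CL20} prove a sharp statement of this kind, replacing a sweepout by the level sets of a Morse function.  We need only a rough version, which has a short proof by way of graphs.

For a set $A$ of vertices in a finite graph, let $e(A)$ be the number of edges with exactly one endpoint in $A$.  Checking one edge at a time gives
\[e(A \cap A') + e(A \cup A') \leq e(A) + e(A').\]
The following argument is due to Bienstock and Seymour~\cite{BS91}.

\begin{lemma}\label{uncross}
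Let $V$ be the vertex set of a finite graph.  Suppose that there is a sequence of subsets $\emptyset = A_0, A_1, \ldots, A_s = V$ with $e(A_i) \leq b$ and $\vert A_i \setminus A_{i-1}\vert \leq b$ for all $i$.  Then there is such a sequence with $A_0 \subset A_1 \subset \cdots \subset A_s$.
\end{lemma}

\begin{proof}
Among all such sequences with the given $s$, choose one that minimizes $\sum e(A_i)$ and, subject to that, minimizes $\sum \vert A_i \vert$.  Suppose that $A_{i-1} \not\subset A_i$, so that $1 < i < s$.  Replacing $A_i$ by $A_{i-1} \cup A_i$ does not enlarge any of the differences $A_j \setminus A_{j-1}$, so minimality implies $e(A_{i-1} \cup A_i) \geq e(A_i)$.  Hence $e(A_{i-1} \cap A_i) \leq e(A_{i-1})$.  Replacing $A_{i-1}$ by the strictly smaller set $A_{i-1} \cap A_i$ does not enlarge any of the differences either, and this contradicts our choice.
\end{proof}

\begin{proposition}\label{function}
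Let $M$ be a closed Riemannian manifold of dimension $n \geq 2$.  Let $\Omega_t \subset M$, for $0 \leq t \leq 1$, be sets of perimeter at most $w$ whose indicator functions form a continuous path from $0$ to $1$ in $L^1(M)$.  Then there is a continuous function $f \co M \rightarrow \mathbb{R}$ such that every fiber has $\HC_{n-1} \leq \const(n) \cdot w$.
\end{proposition}

\begin{proof}
Choose $r$ so small that the exponential map is $2$--bilipschitz on every ball of radius $10r$.  Let $V$ be a maximal set of points at mutual distances at least $r$, and join two of them by an edge if their distance is less than $2r$.  The balls $B(p, r)$ with $p \in V$ cover $M$.  The degrees of the graph and the overlap of the balls $B(p, 3r)$ are at most $\const(n)$.

Let $a_t(p)$ be the fraction of the volume of $B(p, r)$ that lies in $\Omega_t$.  Choose $0 = t_0 < \cdots < t_s = 1$ so that each $a_t(p)$ changes by less than $\frac{1}{4}$ from one time to the next, and put
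\[A_i = \left\{p \in V : a_{t_i}(p) \geq \tfrac{1}{2}\right\}.\]
Suppose that $p \in A_i$, and that either $p \notin A_{i-1}$ or $p$ has a neighbor outside $A_i$.  Then both $\Omega_{t_i}$ and its complement have volume at least $\const(n) \cdot r^n$ in $B(p, 3r)$.  By the relative isoperimetric inequality in a Euclidean ball, $\Omega_{t_i}$ has perimeter at least $\const(n) \cdot r^{n-1}$ inside $B(p, 3r)$.  Thus for each $i$ there are at most $\const(n) \cdot w r^{1-n}$ such points $p$, and the sets $A_i$ satisfy the hypothesis of Lemma~\ref{uncross} with $b = \const(n) \cdot w r^{1-n}$.  We replace them by an increasing sequence.

Let $\ell(p)$ be the least $i$ with $p \in A_i$.  Take a partition of unity $\psi_p$ subordinate to the balls $B(p, r)$, and define $f = \sum_p \ell(p)\psi_p$.  Suppose that $f(x) = y$.  The vertices $p$ with $\psi_p(x) > 0$ are pairwise adjacent.  Either they all have $\ell(p) = y$, or two of them have $\ell(p) < y < \ell(q)$, in which case the edge $pq$ is counted by $e(A_{\lfloor y \rfloor})$.  For a fixed $y$, each alternative allows at most $b$ vertices $p$.  So $f^{-1}(y)$ is covered by at most $2b$ balls of radius $r$, and its content is at most $2br^{n-1} = \const(n) \cdot w$.
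\end{proof}

\begin{proof}[Proof of Theorem~\ref{waist-thm} for $k \geq n-1$]
Let $P \rightarrow Q$ be a $k$--sliced cycle, and let $\varphi \co P \rightarrow M$ have degree $1$ mod $2$, with all slices of volume at most $w$.  The part of $P$ over some component of $Q$ has degree $1$ mod $2$, so we may assume that $Q$ is connected.  If $k = n$, then $Q$ is a point and $\varphi$ is surjective, so $\Vol M \leq w$ and we apply Theorem~\ref{fiber-thm} with $m = 0$.

If $k = n-1$, then $Q$ is a circle $\mathbb{R}/\mathbb{Z}$.  Let $P_t$ be the slice over $t$.  The part of $P$ over $[0, t]$ is a mod $2$ chain with boundary in $P_0 \cup P_t$, so its mod $2$ degree under $\varphi$ is a locally constant function on $M \setminus \varphi(P_0 \cup P_t)$.  Let $\Omega_t$ be the open set where this degree is $1$.  The perimeter of an open set is at most the $(n-1)$--dimensional Hausdorff measure of its topological boundary~\cite[Proposition~3.62]{AFP00}, so $\Omega_t$ has perimeter at most $2w$.

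Up to sets of measure zero, we have $\Omega_0 = \emptyset$ and $\Omega_1 = M$, and $\Omega_t$ and $\Omega_{t'}$ differ only on the image of the part of $P$ over $[t, t']$.  The volume of that image tends to $0$ with $t' - t$, because $\varphi$ is Lipschitz and the slices have dimension less than $n$.  Proposition~\ref{function} now gives a function to which we apply Theorem~\ref{fiber-thm} with $m = 1$, obtaining
\[\UW_{n-1}(M) \leq \const(n) \cdot w^{1/(n-1)}.\qedhere\]
\end{proof}

\section{Higher codimension}\label{section-higher}

A $1$--Lipschitz map of degree $2$ to the unit sphere forces the width to be large, but it sends the $\mathbb{Z}_2$--fundamental class to zero.  We show that such a map is compatible with a tiny $\mathbb{Z}_2$--waist.

\begin{proposition}\label{example}
Let $1 \leq k \leq n-2$.  For every sufficiently large integer $N$ there is a Riemannian manifold $M$, diffeomorphic to $S^n$, that has a $1$--Lipschitz map of degree $2$ to the unit $n$--sphere and satisfies $\Waist_k(M) \leq \const(n) \cdot N^{-k}$.
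\end{proposition}

The construction starts from Guth's method of bending a family of cycles into the $k$--skeleton of a fine grid~\cite{Guth09}.  After bending, each cycle has only a little volume outside the skeleton.  We take $M$ to be a double cover branched along an unknot that runs through all the $k$--faces of the grid.  When a cycle is lifted to $M$, the two lifts of its part in the branch locus coincide, and they cancel mod $2$.  The branch locus has codimension $2$, which is why we need $k \leq n-2$.

\begin{proof}[Proof of Proposition~\ref{example}]
We view $S^n$ as $\mathbb{R}^n \cup \{\infty\}$ and measure distances in $\mathbb{R}^n$ with the Euclidean metric.  Let $N \geq 10\sqrt{n}$, and divide $D = [-N, N]^n$ into unit cubes.  Fix a smooth function $\theta \co \mathbb{R} \rightarrow \mathbb{R}$ with $\theta(t+1) = \theta(t) + 1$, with $\theta = 0$ on $[-\frac{1}{3}, \frac{1}{3}]$, and with $\theta' > 0$ on $(\frac{1}{3}, \frac{2}{3})$.  The bending map
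\[\beta(x_1, \ldots, x_n) = (\theta(x_1), \ldots, \theta(x_n))\]
is $\const(n)$--Lipschitz and moves points by at most $\sqrt{n}$, so it extends to a Lipschitz self-map of $S^n$ of degree $1$.  Let $\rho$ be a smooth map of degree $1$ from $S^n$ to the unit sphere that is constant outside $B(0, N/2)$ and is $(\const(n)/N)$--Lipschitz on $\mathbb{R}^n$.

\emph{The manifold.}  The \textbf{\textit{core}} of a $k$--face of the unit grid in $D$ is the concentric closed $k$--cube of side $\frac{1}{2}$.  The cores are disjoint, and because $k \leq n-2$ they lie in the equatorial $(n-2)$--disks of disjoint smoothly embedded $n$--balls.  By the disk theorem~\cite[Chapter~8]{Hirsch76}, any two orientation-preserving embeddings of a finite disjoint union of $n$--balls in $\mathbb{R}^n$ differ by a compactly supported diffeomorphism.  Compare our balls with small balls whose equatorial disks lie on a round $(n-2)$--sphere.  The image of that sphere is a smooth unknotted $(n-2)$--sphere $\Lambda \subset \mathbb{R}^n$ containing all the cores.

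Using an orthonormal framing, identify the $\eta$--neighborhood of $\Lambda$ with $\Lambda \times \{z \in \mathbb{C} : \vert z \vert < \eta\}$, where $\eta < \frac{1}{12}$ is small enough that the identification is $2$--bilipschitz.  Let $\pi \co M \rightarrow S^n$ be the double cover branched along $\Lambda$, given near $\Lambda$ by $(u, \zeta) \mapsto (u, \zeta^2)$.  Because $\Lambda$ is unknotted, $M$ is diffeomorphic to $S^n$.  The map
\[h = \rho \circ \beta \circ \pi\]
is smooth and has degree $2$.  We give $M$ the metric $g = h^*g_0 + \varepsilon^2 g_1$, where $g_0$ is the metric of the unit sphere, $g_1$ is any metric on $M$, and $\varepsilon > 0$ will be chosen last.  Then $h$ is $1$--Lipschitz.

We also need maps that collapse a neighborhood of the branch locus.  Fix a smooth function $c \co [0, \infty) \rightarrow [0,1]$ equal to $0$ on $[0, \frac{1}{3}]$ and to $1$ on $[\frac{2}{3}, \infty)$.  The formulas
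\[\chi(u, z) = \big(u, c(\vert z \vert/\eta)^2 z\big), \qquad \widetilde{\chi}(u, \zeta) = \big(u, c(\vert \zeta \vert^2/\eta) \zeta\big)\]
extend by the identity to smooth self-maps of $S^n$ and of $M$, with $\pi \circ \widetilde{\chi} = \chi \circ \pi$.  The map $\chi$ is $\const(n)$--Lipschitz, moves points by less than $\frac{1}{12}$, and sends the $\frac{\eta}{3}$--neighborhood of $\Lambda$ into $\Lambda$.

\emph{The slicing map.}  Divide $D$ into cubes of side $\frac{1}{3}$, and divide each of these into the $n!$ simplices spanned by increasing edge paths from its lowest corner to its highest corner.  Coning $\partial D$ to $\infty$ gives a triangulation $\mathcal{T}$ of $S^n$.  We call an interval of the form $[i + \frac{1}{3}, i + \frac{2}{3}]$, with $i \in \mathbb{Z}$, a middle interval.  An $n$--simplex of $\mathcal{T}$ is \textbf{\textit{active}} if it lies in a small cube of $D$ at least $k+1$ of whose factors are middle intervals.

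We claim that there is a map $f \co S^n \rightarrow \mathbb{R}^{n-k}$, affine of rank $n-k$ on every $n$--simplex of $\mathcal{T}$, such that each fiber meets at most $\const(n)$ active simplices.  To construct it, label each vertex in $D$ by the point obtained from it by changing every coordinate of the form $i + \frac{1}{3}$ or $i + \frac{2}{3}$ to $i + \frac{1}{2}$.  Each label occurs in at most $\const(n)$ simplices.  A step along a middle interval does not change the label, so an active simplex has at most $n-k$ different labels.

Assign generic points of $\mathbb{R}^{n-k}$ to the labels and to $\infty$, and extend affinely over each simplex.  The image of an active simplex is then the convex hull of at most $n-k$ generic points, so it lies in a hyperplane.  Because $n-k+1$ generic hyperplanes have no common point, neither do the images of $n-k+1$ active simplices with pairwise disjoint sets of labels.  Given any collection of active simplices whose images have a common point, a maximal subcollection with pairwise disjoint sets of labels therefore has at most $n-k$ members.  Every simplex of the collection shares a label with one of these, so the collection has at most $\const(n)$ members.  This bound persists under small perturbations, because it says that certain finite families of compact sets have empty intersection.  Perturbing the values at the vertices into general position proves the claim.

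\emph{The sliced cycle.}  Subdivide $\mathcal{T}$ so finely that every simplex meeting $\beta^{-1}(\Lambda)$ is mapped by $\beta$ into the $\frac{\eta}{3}$--neighborhood of $\Lambda$.  Let $W$ be the union of the closed $n$--simplices of the subdivision that miss $\beta^{-1}(\Lambda)$, and let $\partial W$ be the union of the $(n-1)$--simplices contained in exactly one of these.  The set
\[\widetilde{W} = \{(x, y) \in W \times M : \beta(x) = \pi(y)\}\]
is an unbranched double cover of $W$.  Let $P$ be obtained from $\widetilde{W}$ by identifying the two points over each point of $\partial W$.  In $P$ every $(n-1)$--simplex lies in exactly two $n$--simplices, so after a barycentric subdivision $P$ is a pseudomanifold.  The projection $P \rightarrow W$ is at most two-to-one.  Composing it with $f$ makes $P$ a $k$--sliced cycle over a piecewise linear $(n-k)$--sphere $Q$ containing the image of $f$.

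If $x \in \partial W$, then $\beta(x)$ is within $\frac{\eta}{3}$ of $\Lambda$, so $\widetilde{\chi}$ takes the same value on the two points of $\pi^{-1}(\beta(x))$.  Thus the formula $\varphi(x, y) = \widetilde{\chi}(y)$ defines a Lipschitz map $\varphi \co P \rightarrow M$.  To find its degree, take a point $y \in M$ such that $\pi(y) \in \mathbb{R}^n$ has no integer coordinate and is at distance greater than $\eta$ from $\Lambda$.  Over a neighborhood of $\pi(y)$ both $\chi$ and $\beta$ are homeomorphisms, and $\beta^{-1}(\pi(y))$ is in the interior of $W$.  Hence $\varphi$ is a homeomorphism over a neighborhood of $y$, and it has degree $1$ mod $2$.

\emph{The volumes of the slices.}  For $(x, y) \in P$ we have
\[h(\varphi(x, y)) = (\rho \circ \beta \circ \chi \circ \beta)(x).\]
This is constant for $x \notin D$, because $\beta \circ \chi \circ \beta$ moves points by less than $N/2$.  Suppose next that $x \in W$ lies in an $n$--simplex of $\mathcal{T}$ in $D$ that is not active.  Then $\beta(x)$ has at least $n-k$ integer coordinates, so it lies in a $k$--face of the unit grid.  It is not in the core of that face, because $\beta(x) \notin \Lambda$, so one further coordinate is within $\frac{1}{4}$ of an integer.  It follows that $\chi(\beta(x))$ has $n-k+1$ coordinates within $\frac{1}{3}$ of integers, and so $\beta(\chi(\beta(x)))$ lies in the $(k-1)$--skeleton of the unit grid.

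Consequently, only the parts of a slice over active simplices contribute to its $k$--volume under $h \circ \varphi$.  A fiber of $f$ meets at most $\const(n)$ active simplices, each in a convex set of dimension at most $k$ and diameter at most $\sqrt{n}$.  The slice covers these sets at most twice, and $\rho \circ \beta \circ \chi \circ \beta$ is $(\const(n)/N)$--Lipschitz.  So every slice has volume at most $\const(n) \cdot N^{-k}$ as measured by $h^*g_0$.

Finally, $P$ and $\varphi$ do not depend on $\varepsilon$, the map $\varphi$ is Lipschitz, and the slices have uniformly bounded volumes in $P$.  Therefore their volumes as measured by $g$ converge uniformly, as $\varepsilon \rightarrow 0$, to their volumes as measured by $h^*g_0$.  For small $\varepsilon$ we get $\Waist_k(M, g) \leq \const(n) \cdot N^{-k}$.
\end{proof}

It remains to check that these spheres have large width, which is a standard nerve argument.

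\begin{proof}[Proof of Theorem~\ref{waist-thm} for $k \leq n-2$]
Let $M$ and $h$ be as in Proposition~\ref{example}, and suppose that $\UW_{n-1}(M) < \frac{\pi}{2}$.  Choose a finite cover by nonempty open sets $U_i$ of diameter less than $\frac{\pi}{2}$, with no point in more than $n$ of them.  Choose points $x_i \in U_i$ and a subordinate partition of unity $\psi_i$.  For $x \in U_i$ the unit vectors $h(x)$ and $h(x_i)$ in $\mathbb{R}^{n+1}$ have positive inner product.  Hence no convex combination of the vectors $h(x_i)$ with $x \in U_i$ is zero, and the map
\[x \mapsto \frac{\sum_i \psi_i(x) h(x_i)}{\vert \sum_i \psi_i(x) h(x_i) \vert}\]
is homotopic to $h$ and factors through the nerve of the cover.  The nerve has dimension at most $n-1$, which contradicts $\deg h = 2$.  Thus $\UW_{n-1}(M) \geq \frac{\pi}{2}$, while $\Waist_k(M) \rightarrow 0$ as $N \rightarrow \infty$.
\end{proof}

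\end{document}
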